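\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{prop}{section}
\numberwithin{equation}{section}
\newtheorem*{definition*}{Definition}
\newtheorem*{claim*}{Claim}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\sys}{sys}

\title{Surface groups are strictly stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fundamental group of a closed orientable surface of genus at least two is stable in permutations in the strict sense: its almost-actions can be corrected without adding points. The stability rate is linear up to a power of a logarithm, and one logarithm cannot be avoided. The main step is a cut-and-paste construction that lowers the degree of an arbitrary finite cover.
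\end{abstract}

\maketitle

\section{Introduction}

A group is stable in permutations if permutations that nearly satisfy its relations are always near permutations that satisfy them exactly. Lazarovich, Levit and Minsky \cite{LLM} proved that surface groups are \emph{flexibly} stable, meaning that the correction is possible after a small proportion of new points is added. They left open whether the new points are needed. We show that they are not.

\subsection*{Strict stability}
Let $S$ be a closed orientable surface of genus $g\ge2$ and write
$$G=\pi_1(S)=\langle\Sigma\mid\omega\rangle,\qquad \Sigma=\{a_1,b_1,\ldots,a_g,b_g\},\qquad \omega=\prod_{i=1}^g[a_i,b_i].$$
Let $F_\Sigma$ be the free group on $\Sigma$ and $\mathrm d_N$ the normalized Hamming metric on the symmetric group $\mathrm S_N$. For $\rho\in\mathrm{Hom}(F_\Sigma,\mathrm S_N)$ put
$$\defect(\rho)=\mathrm d_N(\rho(\omega),\mathrm{id}),\qquad
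\dist(\rho)=\min_{\rho'\in\mathrm{Hom}(G,\mathrm S_N)}\ \sum_{a\in\Sigma}\mathrm d_N(\rho(a),\rho'(a)).$$

\begin{definition*}
The group $G$ is \emph{strictly stable in permutations} if $\dist(\rho)\to0$ as $\defect(\rho)\to0$, uniformly in $N$.
\end{definition*}

Throughout the paper, implied constants depend only on $g$.

\begin{theorem}\label{thm:main}
The group $\pi_1(S)$ is strictly stable in permutations. Moreover, there is a constant $A=A(g)\ge2$ such that every $\rho\in\mathrm{Hom}(F_\Sigma,\mathrm S_N)$ with $\defect(\rho)=\delta>0$ satisfies
$$\dist(\rho)=O\left(\delta\log^2(e/\delta)+\frac{\log^AN}{N}\right).$$
In particular $\dist(\rho)=O(\delta\log^A(e/\delta))$ for all $N$.
\end{theorem}

The rate is not linear.

\begin{theorem}\label{thm:lower}
There is a constant $c=c(g)>0$ such that for every sufficiently small $\delta>0$ there are arbitrarily large $N$ and $\rho\in\mathrm{Hom}(F_\Sigma,\mathrm S_N)$ with $\defect(\rho)\le\delta$ and $\dist(\rho)\ge c\,\delta\log(1/\delta)$.
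\end{theorem}

Thus Theorem \ref{thm:main} is optimal up to the power of the logarithm. The lower bound persists when points may be added, so the flexible rate $\delta\log(1/\delta)$ of \cite{LLM} is sharp. We expect this to be the strict rate as well, but we do not prove it.

\subsection*{On our method}
In view of \cite{LLM}, the problem is to remove points from a genuine action.

\begin{theorem}\label{thm:shrink}
Let $G$ act on $M$ points and let $1\le k\le M$ be an integer. There is an action of $G$ on $M-k$ points whose Schreier graph differs from the given one in
$$O\left(k\log(eM/k)+\log^AM\right)$$
edges, where $A=A(g)$.
\end{theorem}

An action is a cover $C$ of $S$. We divide $C$ into $M$ cells, using very few vertices and long thin sides. Every kind of side occurs equally often with a cell on its left and with a cell on its right. These linear conditions survive if we delete the same proportion of the cells of each shape, so the exposed sides can be glued to one another. Branching appears only at the vertices. A vertex near a handle can be repaired by regluing that handle, and the other vertices are scarce because planar regions grow exponentially. This treats $k\ge M^{1-\varepsilon}$ and already gives strict stability. See Section \ref{sec:cells}.

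Smaller values of $k$ are needed for the near-linear rate. If almost all of $C$ lies near short loops, then these loops can replace the handles (Section \ref{sec:short}). Otherwise we assemble the two halves of $S$ inside $C$ by regluing pairs of parallel closed curves, and then cut these halves out (Section \ref{sec:large}).

\subsection*{Stability and related works}
Strict stability is known for finite groups \cite{GR}, finitely generated abelian groups \cite{AP}, polycyclic groups \cite{BLT} and finitely generated virtually free groups \cite{LL}. Stability rates were introduced by Becker and Mosheiff \cite{BM}. Becker and Lubotzky \cite{BL} showed that infinite sofic groups with property (T) are not strictly stable, by removing a point from an action. Flexible stability does not imply strict stability in general, as the recent work of Thom on $\mathrm{SL}_d(\mathbb Z)$ shows \cite{Th}.

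The question for surface groups appears in \cite{BL,LLM,Io} and is still recorded as open in \cite{LS}. The closest earlier result is that of \cite{LLM}. We use it as an input and adopt its cut-and-paste viewpoint. Building covers from pieces subject to linear matching conditions is a familiar idea, used for instance in \cite{KM,LL}. Our parallel curves are found by Janzer's method of counting closed walks without conflicts \cite{Ja}, in the weighted form of \cite{JS,KLLT}. Janzer applied this method to disjoint cycles carrying the same colours, which is the combinatorial counterpart of our use of it.

\section{Covers and the edit distance}

Represent $\Sigma$ by a rose $\mathcal R\subset S$ with vertex $x_0$, whose complement is an open $4g$-gon $\Pi$ with boundary word $\omega$. Fix a point $*\in\Pi$. For a finite $F_\Sigma$-set $X$ let $b(X)$ be the number of points moved by $\omega$.

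Covers are finite and unramified, and may be disconnected or empty. We identify a cover $p:C\to S$ with the $F_\Sigma$-set $p^{-1}(x_0)$, whose Schreier graph is $p^{-1}(\mathcal R)$. Thus $|C|$ is the degree, and covers correspond to the sets $X$ with $b(X)=0$.

\begin{definition*}
The \emph{edit distance} $D(X,Y)$ is the minimum, over all identifications of a subset of $X$ with a subset of $Y$, of the number of labelled edges lying in exactly one of the two Schreier graphs.
\end{definition*}

The function $D$ satisfies the triangle inequality, and $2g\,\bigl||X|-|Y|\bigr|\le D(X,Y)$. If $X$ is given by $\rho\in\mathrm{Hom}(F_\Sigma,\mathrm S_N)$, then $2N\dist(\rho)$ is the least value of $D(X,C)$ over covers $C$ of degree $N$.

Put $\Phi_M(b)=b\log(eM/b)$ and $\Phi_M(0)=0$. This is increasing in $M$ and in $b\in[0,M]$. The following is \cite[Theorem 1.1]{LLM} with the rate stated after it.

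\begin{theorem}[Lazarovich--Levit--Minsky]\label{thm:LLM}
There is a constant $c_0=c_0(g)$ such that every finite $F_\Sigma$-set $X$ admits a cover $C$ with $|C|\ge|X|$ and $D(X,C)\le c_0\Phi_{|X|}(b(X))$. In particular $|C|-|X|\le c_0\Phi_{|X|}(b(X))$.
\end{theorem}

\subsection*{The dual graph}
Let $C$ be a cover of degree $M$, and let $\Gamma\subset C$ be the preimage of the rose at $*$ dual to $\mathcal R$. It is a $4g$-regular graph on $M$ vertices, and each vertex $v$ lies in its own lift $\Pi_v$ of $\Pi$. The faces of $\Gamma$ are called \emph{tiles}. Each tile is a $4g$-gon containing one point over $x_0$.

The \emph{label} of a path in $\Gamma$ is its projection to $S$. A path is determined by its label and the position of any one of its vertices. Cycles are based and oriented. Write $B(v,s)$ for the subgraph induced on the vertices within graph distance $s$ of $v$. A connected subgraph is \emph{planar} if its regular neighbourhood in $C$ has genus zero.

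\begin{lemma}\label{lem:growth}
Let $H$ be a connected planar subgraph with $n$ vertices. Then at least $n$ of the half-edges at these vertices are missing from $H$. Consequently, a planar ball $B(v,s)$ has at least $(1+\frac1{4g})^s$ vertices.
\end{lemma}

\begin{proof}
Suppose that $m$ half-edges are missing, so that $H$ has $2gn-m/2$ edges. A boundary component of the regular neighbourhood either bounds a tile or crosses a missing half-edge. Counting corners shows that there are at most $n$ of the first kind, and there are at most $m$ of the second. Euler's formula gives $2\le n-(2gn-m/2)+n+m$, whence $m\ge n$.

The half-edges missing from $B(v,j)$ lead to vertices at distance $j+1$, and each of these receives at most $4g$ of them. This gives the second statement.
\end{proof}

\section{Cells and their removal}\label{sec:cells}

Fix a cover $C$ of degree $M$ and an integer $R\ge1$.

A \emph{left dumbbell} with label $u$ consists of two disjoint simple cycles in $\Gamma$ with label $u$ and a simple path joining them, called the \emph{bar}. The bar meets the cycles only at its endpoints and leaves both of them to the left. Right dumbbells are defined likewise. Two dumbbells are \emph{parallel} if they are related by an isomorphism preserving labels and base points. A label $u$ is \emph{$R$-abundant} if there are at least $\sqrt M$ disjoint parallel left dumbbells with label $u$ and at most $R$ edges, and the same holds for right dumbbells.

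\begin{definition*}
A \emph{marked forest of depth $R$} is a spanning forest of $\Gamma$ with a root in each tree, such that every vertex is joined to its root by at most $R$ edges of the forest. Each root is assigned one of three kinds.
\begin{enumerate}
\item At a \emph{handle root}, the vertices of its tree induce a non-planar subgraph.
\item At a \emph{loop root}, there is a simple cycle based at the root, with $R$-abundant label, all but one of whose edges lie in the tree.
\item At a \emph{bare root}, nothing is required.
\end{enumerate}
\end{definition*}

Loop roots will be used only in Section \ref{sec:short}.

\begin{prop}\label{prop:removal}
There is a constant $\kappa=\kappa(g)$ with the following property. Suppose that $\Gamma$ has a marked forest of depth $R$ with $n_0$ bare roots, whose trees contain $m_0$ vertices in total. Let $1\le k\le M$. If there are loop roots, assume that $ke^{\kappa R}\le\sqrt M$. Then there is an $F_\Sigma$-set $X$ with $|X|\le M-k$ and
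$$D(C,X)\le\kappa Rk+e^{\kappa R},\qquad b(X)\le\min\left\{n_0,\frac{\kappa km_0}{M}\right\}+e^{\kappa R}\sqrt k.$$
\end{prop}

\subsection*{The cell decomposition}
Give $S\setminus\{x_0\}$ a complete hyperbolic metric in which $\Pi$ is an ideal polygon, and pull it back to $C^\circ=C\setminus p^{-1}(x_0)$.

An edge $e$ outside the forest extends through the forest to a path $\hat e$ from a root to a root. This path has length at most $2R+1$, does not backtrack and has no root in its interior. The geodesic in $C^\circ$ homotopic to $\hat e$ relative to its endpoints is called an \emph{arc}, and it inherits the label of $\hat e$. It visits the polygons $\Pi_v$ in the order in which $\hat e$ visits the vertices $v$. So it begins and ends with a radius in the polygon of a root, and in between it consists of chords of polygons containing no root.

\begin{lemma}\label{lem:cells}
The arcs are simple and disjoint away from the roots. They cut $C$ into $M$ open discs, called \emph{cells}, each of which has at most $4g$ sides and contains one point over $x_0$. At most $4gm_0$ cells have a corner at a bare root.
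\end{lemma}

\begin{proof}
Shrinking each tree to its root turns the paths $\hat e$ into disjoint topological arcs, and turns the tiles into discs with the stated properties. A geodesic arc passes through the same polygons as its topological counterpart, so the two are homotopic in $C^\circ$ without crossing a root.

In the universal cover of $C^\circ$, two lifted geodesic arcs meet at most once. If they share an endpoint they meet nowhere else. Otherwise their intersection number modulo $2$ is that of the topological arcs, which is zero. Hence the geodesic arcs are simple and disjoint, and the two systems of arcs are isotopic relative to the roots \cite[\S1.2 and \S2.3]{FM}.
\end{proof}

\subsection*{Deleting cells and regluing}

\begin{proof}[Proof of Proposition \ref{prop:removal}]
There are four steps.

\smallskip\noindent(1) \emph{Colours and types.}
The arcs with both ends at a given handle root form a one-vertex ribbon graph of positive genus, so two of them alternate around the root. Orient them and denote their labels by $u$ and $w$, so that the counterclockwise order is: start of $u$, start of $w$, end of $u$, end of $w$. Give the root the \emph{colour} $(u,w)$. At a loop root the given cycle is a path $\hat e$. Choose the corresponding arc and colour the root by its label $u$. The arcs just chosen are \emph{special}. All bare roots receive one further colour.

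The \emph{type} of an oriented arc consists of its label and the colours of its ends. No label equals its inverse, so we can orient the remaining arcs in a way that depends only on their types. An arc having the type of a special arc is special. The \emph{type} of a cell is the cyclic list of the types of its sides, read with the boundary orientation. There are $e^{O(R)}$ colours and types.

\smallskip\noindent(2) \emph{Deleting cells.}
If there are $n_\tau$ cells of type $\tau$, select $\lceil kn_\tau/M\rceil$ of them. The number $k'$ of selected cells satisfies $k\le k'\le k+e^{O(R)}$. Call a root \emph{active} if it is a corner of a selected cell. There are at most $4gk'$ active roots. By Lemma \ref{lem:cells}, the number of active bare roots is at most
\begin{equation}\label{eq:bare}
\min\left\{n_0,\ 16g^2km_0/M+e^{O(R)}\right\}.
\end{equation}

Cut $C$ along the sides of the selected cells and along the special arcs at active roots. Each cut arc leaves a left and a right \emph{bank}. Discard the selected cells together with their banks.

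Taken over all cells of $C$, each type of arc occurs equally often with the cell on its left and on its right. For the selected cells this holds up to rounding errors. So the differences between the numbers of remaining left and right banks, summed in absolute value over all types, are bounded by some $f$ with $1\le f\le e^{O(R)}$.

For each non-special type, glue left banks to right banks in pairs for as long as possible. All gluings are made compatibly with $p$. At most $f$ non-special banks are left over, and we call them \emph{free}.

\smallskip\noindent(3) \emph{Gluing the special banks.}
Consider the corners of the remaining cells at active roots. They are joined along glued or uncut arcs into maximal chains and cycles, each of a single colour. Call a cycle \emph{regular} if its total angle is $2\pi$.

Fix a handle colour or a loop colour. Its special arcs determine four or two directions at $*$. No corner of this colour contains one of these directions in its interior, and a side of such a corner in one of these directions is special. So at present the corners of this colour form chains, each lying between two consecutive special directions. All but at most $2f$ of the chains span the whole angle between them. We will glue the special banks so that
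\begin{equation}\label{eq:chains}
\text{all but $O(f+\sqrt{k'})$ chains of this colour lie in regular cycles,}
\end{equation}
leaving $O(f)$ further banks free.

\smallskip\emph{A handle colour $(u,w)$.} Let $U^+,U^-$ be the sets of left and right special banks of this colour with label $u$, and define $W^+,W^-$ likewise. Following the chains counterclockwise gives partial bijections
$$q_1:U^+\to W^-,\quad q_2:W^+\to U^+,\quad q_3:U^-\to W^+,\quad q_4:W^-\to U^-,$$
each of which misses $O(f)$ elements of its source and of its target. Add $O(f)$ dummy elements to equalize the four sets, and extend the $q_i$ to bijections. Suppose that we glue according to bijections $\phi:U^+\to U^-$ and $\psi:W^-\to W^+$, leaving free the banks matched with dummies. Composing from left to right, one full turn induces the permutation
$$q_1\psi q_2\phi q_3\psi^{-1}q_4\phi^{-1}=xyx^{-1}zy^{-1}$$
of $U^+$, where $x=q_1\psi q_2$, $y=\phi q_3q_2$ and $z=q_1q_4q_3q_2$. It is conjugate to $(y^{-1}xyx^{-1})z$. The permutations $x$ and $y$ can be prescribed arbitrarily, and every even permutation is a commutator in the symmetric group \cite{Ore}. So we can make the full turn the identity or a transposition. All but $O(f)$ of its fixed points use only original values of the $q_i$, and each such fixed point gives a regular cycle. This proves \eqref{eq:chains}.

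\smallskip\emph{A loop colour $u$.} Define $U^\pm$ as before. The chain at the end of a bank leads to the start of another bank on the same side. This defines partial permutations $\lambda^\pm$ of $U^\pm$, each undefined on $O(f)$ elements. A gluing $\phi:U^+\to U^-$ creates a regular cycle for every bank $a$ with $\phi(\lambda^+(a))=\lambda^-(\phi(a))$.

The cycles of $\lambda^+$ have $O(\sqrt{k'})$ different lengths. Pair off cycles of equal length. String together the unpaired cycles and the $O(f)$ incomplete orbits, and divide the string into two cycles of equal length, dropping at most one element. Thus $\lambda^+$ agrees, outside $O(f+\sqrt{k'})$ elements, with $\alpha^+\oplus\alpha^+$ for a permutation $\alpha^+$ of some number $n^+$ of points. Define $\alpha^-$ and $n^-$ likewise. Then $|n^+-n^-|=O(f)$.

Take $n^-$ parallel left dumbbells and $n^+$ parallel right dumbbells with label $u$. Over all colours we need $O(k')$ dumbbells. They have $O(Rk')$ vertices in total, and so do the paths $\hat e$ of the cut arcs. Since $ke^{\kappa R}\le\sqrt M$, for large $\kappa$ we may choose the dumbbells disjoint from each other and from these paths.

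Realize each cycle of a dumbbell as a geodesic loop at its base vertex. Realize the bars as parallel simple paths through the polygons of their vertices, ending at interior points of these loops. Cut along the loops and the bars, and treat the base vertices as further active roots of colour $u$, each with two corners. Reglue the bars of the left dumbbells according to $\alpha^-$ and those of the right dumbbells according to $\alpha^+$. This regluing only exchanges isometric pieces.

The left dumbbells add two conjugates of $\alpha^-$ to $\lambda^+$, one from each end of the bars, and add $2n^-$ fixed points to $\lambda^-$. The right dumbbells have the symmetric effect. After relabelling, both $\lambda^+$ and $\lambda^-$ now agree with
$$\alpha^+\oplus\alpha^+\oplus\alpha^-\oplus\alpha^-\oplus\mathrm{id}_{2\min\{n^+,n^-\}}$$
outside $O(f+\sqrt{k'})$ elements. Gluing corresponding banks gives \eqref{eq:chains}.

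\smallskip\noindent(4) \emph{Reading off the permutations.}
Let $p:Y\to S$ be the resulting space and put $X=p^{-1}(x_0)$, so that $|X|=M-k'$. A petal of $\mathcal R$ lifts from any point of $X$ unless the lift runs into a free bank. This defines partial permutations of $X$, which we complete arbitrarily. An edge of the Schreier graph of $C$ survives unless it meets a cut or starts at a deleted point. Hence $D(C,X)=O(Rk')$.

The word $\omega$ is read along $\partial\Pi$ starting at a certain ideal vertex. For $x\in X$, let $\Pi(x)$ be the component of $p^{-1}(\Pi)$ having this ideal vertex at $x$. If $p$ maps $\Pi(x)$ isometrically onto $\Pi$, then $\omega$ fixes $x$. There are two kinds of components.

The polygons of active roots are divided into sectors, one for each corner, and the sectors are glued exactly as the corners are. A regular cycle gives a copy of $\Pi$. The number of points $x$ belonging to the other components of this kind is the number of times that the corners outside regular cycles cover the direction from $*$ to our ideal vertex. The bare colour contributes at most \eqref{eq:bare}. Each chain in \eqref{eq:chains} covers this direction at most once, so the other colours contribute $e^{O(R)}\sqrt k$.

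The remaining polygons are cut along disjoint chords, apart from the bars, whose regluing does not change the shapes of the pieces. Since every chord separates $\Pi$, a component assembled from such pieces embeds in $\Pi$. It therefore accounts for at most one $x$, and it is all of $\Pi$ unless one of its chords lies on a free bank. There are $e^{O(R)}$ such chords. Adding the contributions gives the bound on $b(X)$.
\end{proof}

\begin{cor}\label{cor:large k}
There is $\varepsilon=\varepsilon(g)>0$ such that, for large $M$ and $M^{1-\varepsilon}\le k\le M$, every cover of degree $M$ is within distance $O(\Phi_M(k))$ of a cover of degree at most $M-k/2$.
\end{cor}

\begin{proof}
Put $\eta=k/(eM)\le1/e$. Fix a constant $j\ge2$, independent of $k$ and $M$, so large that $c_0\Phi_M(2M\eta^j)\le k/2$. Let $s=O(\log(1/\eta))$ be the least integer with $(1+\frac1{4g})^s\ge\eta^{-j}$.

Take as roots a maximal set of vertices at pairwise distances greater than $2s$, and take a forest of shortest paths to this set. It has depth $R=2s$, and the tree of a root $v$ contains all vertices of $B(v,s)$. Declare $v$ a handle root if this ball is non-planar, and bare otherwise. Lemma \ref{lem:growth} gives $n_0\le M\eta^j$.

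Since $e^{\kappa R}=\eta^{-O(1)}$, we have $e^{\kappa R}\sqrt k\le M\eta^j$ if $\varepsilon$ is small and $M$ is large. Proposition \ref{prop:removal} gives $X$ with $|X|\le M-k$, $D(C,X)=O(\Phi_M(k))$ and $b(X)\le2M\eta^j$. By Theorem \ref{thm:LLM}, there is a cover within distance $k/2$ of $X$.
\end{proof}

\section{Covers with many short loops}\label{sec:short}

For a vertex $v$ of $\Gamma$, let $\sys(v)$ be the least length of a closed path through $v$ that is essential in $C$.

\begin{prop}\label{prop:short}
For every $A_1\ge1$ there is $A_2$ such that the following holds for large $M$. Let $C$ be a cover of degree $M$ in which at most $M/\log^2M$ vertices satisfy $\sys(v)>A_1\log\log M$. Put $k=\lceil\log^{A_2}M\rceil$. Then $C$ is within distance $k\log M$ of a cover of degree at most $M-k/2$.
\end{prop}

We first need a one-sided version of Lemma \ref{lem:growth}. The \emph{left $s$-sphere} of a simple cycle $\gamma$ is the set of vertices at distance exactly $s$ from $\gamma$ having a shortest path to $\gamma$ that arrives from the left.

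\begin{lemma}\label{lem:sphere}
Let $\gamma$ be an essential simple cycle of length at most $r$ and let $s>8gr$. If the vertices within distance $s$ of $\gamma$ induce a planar subgraph, then the left $s$-sphere of $\gamma$ has at least $(1+\frac1{8g})^{s-1-8gr}$ vertices. The same holds on the right.
\end{lemma}

\begin{proof}
The cycle $\gamma$ separates the regular neighbourhood of this subgraph. Let $H_j$ consist of $\gamma$ and the part to its left of the subgraph induced on its $j$-neighbourhood. Let $n_j$ be the number of vertices of $H_j$.

For $j<s$, at most $4gr$ of the half-edges missing from $H_j$ lie to the right of $\gamma$, and the others lead to new vertices of $H_{j+1}$. There is at least one of the latter, since otherwise $H_j$ and the tiles it encloses would form a disc bounded by $\gamma$. So Lemma \ref{lem:growth} gives
$$n_{j+1}-n_j\ge\max\left\{1,\frac{n_j-4gr}{4g}\right\}.$$
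For $j\ge8gr$ we get $n_j\ge8gr$ and hence $n_{j+1}-n_j\ge n_j/8g$. The left $s$-sphere has $n_s-n_{s-1}$ vertices, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Put $r=\lceil A_1\log\log M\rceil$ and $T=(4g+1)^r\ge\log^2M$. Then $T$ bounds the number of labels of length at most $r$ and the size of any $r$-ball. Choose $s=O(r)$ so that the bound in Lemma \ref{lem:sphere} exceeds $2r^2T^3$, and put $s'=s+r$.

Call a vertex $v$ \emph{planar} if $B(v,s')$ is planar. Call a label of length at most $r$ \emph{frequent} if it labels essential simple cycles based at $M/T^3$ or more planar vertices.

\begin{claim*}
A frequent label $u$ is $2s'$-abundant.
\end{claim*}

\begin{proof}[Proof of Claim]
A vertex lies on at most $r$ cycles with label $u$. So we can choose $n\ge M/(r^2T^3)$ disjoint ones based at planar vertices. Pair off cycles whose left $s$-spheres intersect, for as long as possible. The unpaired cycles have disjoint spheres, so there are at most $M/(2r^2T^3)\le n/2$ of them.

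Suppose that $z$ lies in the left $s$-spheres of both $\gamma$ and $\gamma'$. Since $z$ is equidistant from the two cycles, its shortest paths to them avoid both until their last vertices. The union of two such paths contains the bar of a left dumbbell with at most $2s'$ edges.

We obtain at least $n/4$ distinct left dumbbells. They fall into $e^{O(s)}$ parallelism classes, and a vertex lies on at most $2s'$ members of one class. Hence some class has $Me^{-O(s)}\ge\sqrt M$ disjoint members. The same argument applies on the right.
\end{proof}

Call a vertex an \emph{anchor} if it is not planar or is the base of a simple cycle with frequent label. A vertex with $\sys\le r$ is within distance $r$ of the base of an essential simple cycle of length at most $r$. At most $T\cdot M/T^3$ such bases fail to be anchors. Therefore all but $M/\log^2M+M/T\le2M/\log^2M$ vertices are within distance $r$ of an anchor.

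Let $V_1$ be a maximal set of anchors at pairwise distances greater than $2s'$. Let $V_2$ be a maximal set of vertices at distance greater than $6s'$ from $V_1$ and from each other. Take a forest of shortest paths to $V_1\cup V_2$, and declare the roots in $V_2$ bare. A vertex within distance $r$ of an anchor is within $3s'$ of $V_1$, and hence farther than $3s'$ from $V_2$. So $m_0\le2M/\log^2M$.

The tree of $v\in V_1$ contains the vertices of $B(v,s')$. If $v$ is not planar, declare it a handle root. Otherwise, rebuild its tree on the same vertices, starting from its frequent cycle with one edge removed and extending by shortest paths. By the Claim, $v$ is then a loop root. We obtain a marked forest of depth $R=7s'$.

The quantity $e^{\kappa R}$ is bounded by a fixed power of $\log M$. Choose $A_2$ so that $e^{\kappa R}\le\sqrt k/\log^2M$. For large $M$ we have $ke^{\kappa R}\le\sqrt M$, and Proposition \ref{prop:removal} gives $X$ with
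$$|X|\le M-k,\qquad D(C,X)=O(rk),\qquad b(X)=O(k/\log^2M).$$
By Theorem \ref{thm:LLM} there is a cover within distance $O(k/\log M)$ of $X$. It has the required properties.
\end{proof}

\section{Covers with large injectivity radius}\label{sec:large}

We now treat the covers not handled by Proposition \ref{prop:short}.

\begin{prop}\label{prop:large}
There is $A_1=A_1(g)\ge1$ such that the following holds for large $M$. Let $C$ be a cover of degree $M$ in which at least $M/\log^2M$ vertices satisfy $\sys(v)>A_1\log\log M$. Then $C$ is within distance $O(\log M)$ of a cover of degree $M-1$.
\end{prop}

\subsection*{Closed walks without conflicts}
The next lemma is a variant of the key lemma of \cite{Ja}, with the weights of \cite{JS,KLLT}.

\begin{lemma}\label{lem:walk}
Let $K$ be a loopless multigraph with $n$ vertices, none of them isolated, and let $\Lambda>1$. There is an integer $m$ with $2\le m\le2+\log n/\log\Lambda$ and the following property. Suppose that each walk of length $m$ forbids at most a fraction $\mu$ of the edges at its last vertex, where $16m^2\mu\Lambda<1$. Then there is a closed walk of length $2m$ in which, in either direction, no step is forbidden by the $m$ steps cyclically preceding it.
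\end{lemma}

\begin{proof}
Let $(\xi_j)$ be the simple random walk on $K$ and $P$ its transition matrix. The numbers $h_j=\operatorname{tr}P^{2j}$ lie in $[1,n]$, so some $m$ in the stated range satisfies $h_{m-1}\le\Lambda h_m$.

Weight a closed walk of length $2m$ by the product of the reciprocals of the degrees of its vertices. The weights are invariant under rotation and reversal, and their sum is $h_m$. Let $E$ be the event that step $m+1$ is forbidden by the first $m$ steps. The closed walks for which this happens have total weight
$$Q=\sum_z\mathbb E_z\left[1_E\,P^{m-1}(\xi_{m+1},z)\right].$$
By the Cauchy--Schwarz inequality,
$$Q^2\le\sum_z\mathbb E_z\left[1_E\,P^m(\xi_m,z)\right]\cdot\sum_z\mathbb E_z\left[\frac{P^{m-1}(\xi_{m+1},z)^2}{P^m(\xi_m,z)}\right].$$
The first factor is at most $\mu h_m$. Since $\deg(z)P^j(z,x)=\deg(x)P^j(x,z)$, the second is at most
$$\sum_{z,x,y}\frac{\deg x}{\deg z}P(x,y)P^{m-1}(y,z)^2=\sum_{z,y}\frac{\deg y}{\deg z}P^{m-1}(y,z)^2=h_{m-1}.$$
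Summing over the $2m$ positions and two directions, the closed walks with a forbidden step have weight at most $4m\sqrt{\mu\Lambda}\,h_m<h_m$.
\end{proof}

\subsection*{Hexagons and parallel curves}
In this section we use a hyperbolic metric on the closed surface $S$. Glue $2g-2$ regular right-angled hexagons orientably along alternate sides, following a connected loopless cubic multigraph. The result is a surface $S^+$ with geodesic boundary, and we identify $S$ with its double $S^+\cup S^-$. Thus $S$ consists of $4g-4$ hexagons. It has $6g-6$ \emph{inner sides}, namely those not on $\partial S^+$, and each of them belongs to two distinct hexagons.

In the hyperbolic plane, the lines through the three inner sides of a hexagon are pairwise ultraparallel. The \emph{bow-tie} of an inner side $\sigma$ is the union of $\sigma$ and two sectors of half-angle $\theta$, based at its endpoints and centred on its prolongation. Fix $0<\theta<\pi/4$ so small that the three bow-ties are disjoint. Each of them meets the hexagon only in its own side. Let $\mathcal B_t(\sigma)$ be the bow-tie with its sectors truncated at radius $2t$. We use the same notation in $C$ wherever the injectivity radius exceeds $100t$.

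Two parametrized curves in $C$ are \emph{parallel} if they have the same projection to $S$. Put $\ell=\log M$ and let $(\sigma',\sigma'')$ be a pair of lifts to $C$ of an inner side $\sigma$.
\begin{itemize}
\item A \emph{closure} of the pair consists of two disjoint parallel simple closed curves of length at most $200\ell$, containing $\sigma'$ and $\sigma''$ as corresponding subarcs.
\item The pair is \emph{$t$-spacious} if $\sigma'$ and $\sigma''$ are more than $100t$ apart and the injectivity radius exceeds $100t$ along both.
\item A \emph{$t$-obstacle} for such a pair is a set $Z\subset C$ that can be covered by at most $e^{t/20}$ unit balls and meets $\mathcal B_t(\sigma')\cup\mathcal B_t(\sigma'')$ only within $\sigma'\cup\sigma''$.
\item The pair is \emph{$t$-blocked} if it is $t$-spacious and has a $t$-obstacle that meets every closure outside $\sigma'\cup\sigma''$.
\end{itemize}

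\begin{lemma}\label{lem:closing}
If $M$ is large and $100\log\ell\le t\le\ell$, then at most $e^{-t/20}M^2$ pairs of lifts of $\sigma$ are $t$-blocked.
\end{lemma}

\begin{proof}
Suppose that there are more, and fix a blocking obstacle for each of them.

An \emph{arm} at an endpoint of $\sigma$ is a geodesic segment from that endpoint to a point over $*$, making an angle at most $\theta/2$ with the prolongation of $\sigma$ and having length between $t-2\operatorname{diam}S-1$ and $t$. Comparing areas in the hyperbolic plane shows that the number of arms at each endpoint is of order $e^t$.

A blocked pair, together with an arm at each endpoint of $\sigma$, gives two parallel paths of the form arm, side, arm. We call them \emph{strands}. They are simple and disjoint, and lie in the two bow-ties. Regard the two strands as an edge $e$ of a multigraph whose vertices are the $M^2$ ordered pairs of points over $*$. Let $Z(e)$ be the union of the strands and the obstacle of the pair. The multigraph has at least a constant times $e^{2t-t/20}M^2$ edges. Hence it has a subgraph $K$ whose minimum degree is at least a constant times $e^{2t-t/20}$.

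Say that an edge leaving a vertex \emph{hits} a subset of $C$ if one of its strands meets the subset after travelling more than $t/2$, or ends within distance $t/2$ of it.

\begin{claim*}
At any vertex of $K$, only $O(e^{3t/2})$ of the outgoing edges hit a given unit ball $B$.
\end{claim*}

\begin{proof}[Proof of Claim]
An outgoing edge is determined by either of its strands, so consider those starting at one of the two points of the vertex. Lift them to the hyperbolic plane with a common starting point. As the injectivity radius there exceeds $90t$, only one lift of $B$ is relevant.

The first arm is determined by the lift of $\sigma$ and the endpoint at which it arrives. The lifts of $\sigma$ and of $*$ are uniformly discrete, so we may count them by area. A unit ball at distance at least $t/2-2$ subtends an angle $O(e^{-t/2})$. It follows that $O(e^{t/2})$ first arms meet $B$ after travelling more than $t/2$, and $O(e^{t/2})$ of them arrive at a lift of $\sigma$ within distance $t/2$ of $B$. Each of these has $O(e^t)$ continuations. For each of the other $O(e^t)$ first arms, the same estimates show that $O(e^{t/2})$ second arms meet $B$ or end within distance $t/2$ of it.
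\end{proof}

Apply Lemma \ref{lem:walk} with $\Lambda=e^{t/10}$, so that $m\le2+20\ell/t$. Let a walk $e_1,\ldots,e_m$ forbid the edges that hit $Z(e_1)\cup\cdots\cup Z(e_m)$. This set is covered by $O(me^{t/20})$ unit balls. By the Claim we may take $\mu=O(me^{-2t/5})$, and then $m^2\mu\Lambda=O(\ell^3e^{-3t/10})$ tends to zero. We obtain a closed walk $e_1,\ldots,e_{2m}$ with no forbidden step. Its strands form two parallel closed curves of length at most $6mt\le200\ell$.

Let $i\ne j$, and traverse the walk in a direction in which $e_j$ follows $e_i$ within $m$ steps. The strands of $e_j$ miss $Z(e_i)$ beyond their initial segments of length $t/2$. If $e_j$ is not the immediate successor of $e_i$, then the edge before it ends more than $t/2$ away from $Z(e_i)$, so the initial segments miss $Z(e_i)$ too.

Suppose that $e_j$ is the immediate successor. Its initial segments are radii of the balls of radius $t/2$ about the endpoints of $e_i$. For large $t$ these balls lie inside the sectors of the bow-ties of $e_i$, so each meets $Z(e_i)$ in a single radius. If the two radii coincided, then $e_j$ would meet $Z(e_i)$ after travelling more than $t/2$. So they meet only at the centre.

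Thus the two closed curves are simple and disjoint. They form a closure of the pair belonging to $e_1$, and they meet its obstacle only within that pair. This is a contradiction.
\end{proof}

\subsection*{Cutting out a copy of $S$}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Enumerate the inner sides as $\sigma_1,\ldots,\sigma_J$, where $J=6g-6$, and put $t_j=100^{J-j+1}\log\ell$. Word length in $\pi_1(S,*)$ is comparable to hyperbolic displacement. So if $A_1$ is large enough, each hexagon has at least $M/\ell^2$ lifts on which the injectivity radius exceeds $100t_1$. Choose one such lift of each hexagon, uniformly and independently.

The two hexagons containing $\sigma_j$ determine a pair $(\sigma_j',\sigma_j'')$. By Lemma \ref{lem:closing}, it is $t_j$-blocked with probability at most $e^{-t_j/20}\ell^4\le1/\ell$. Two chosen hexagons are within distance $100t_1$ with probability $O(e^{100t_1}\ell^2/M)$, which tends to zero. We may therefore fix a choice in which the hexagons are pairwise more than $100t_1$ apart and no pair $(\sigma_j',\sigma_j'')$ is $t_j$-blocked.

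Choose closures of these pairs in the order $j=1,\ldots,J$. At stage $j$, let $Z_j$ be the union of the chosen hexagons, the closures already chosen, and the bow-ties $\mathcal B_{t_i}(\sigma_i')$ and $\mathcal B_{t_i}(\sigma_i'')$ for $i>j$. It is covered by $O(\ell+e^{t_j/50})\le e^{t_j/20}$ unit balls. The earlier closures were chosen to avoid the bow-ties of stage $j$, so $Z_j$ is a $t_j$-obstacle. Hence some closure meets $Z_j$ only in $\sigma_j'\cup\sigma_j''$, and we choose it.

This gives $2J$ disjoint simple closed curves. Cut along them, and glue the left bank of each curve to the right bank of its parallel partner. The result is again a cover of degree $M$. In it the chosen hexagons are joined along all of their inner sides, so they form disjoint copies of $S^+$ and $S^-$. Delete the interiors of these two copies and glue the two exposed boundaries compatibly with $p$. We obtain a cover of degree $M-1$.

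An edge of the Schreier graph is affected only if it meets a chosen curve or hexagon, and there are $O(\ell)$ such edges.
\end{proof}

\section{Proof of strict stability}

\begin{proof}[Proof of Theorem \ref{thm:shrink}]
It suffices to find a cover of degree at most $M-k$ within the stated distance. Adding copies of $S$ to make the degree exactly $M-k$ then at most doubles the distance. The statement is trivial if $M$ is bounded or $k>M/2$. If $M^{1-\varepsilon}\le k\le M/2$, apply Corollary \ref{cor:large k} with $2k$ in place of $k$.

Suppose that $k<M^{1-\varepsilon}$. Take $A_1$ from Proposition \ref{prop:large} and the corresponding $A_2\ge1$ from Proposition \ref{prop:short}. One of these two propositions applies to every cover of large degree. Apply them repeatedly until the degree is at most $M-k$.

Each step is guaranteed to lower the degree by some amount $d$ with $1\le d\le\log^{A_2}M$, and moves the cover a distance $O(d\log M)$. These amounts add up to at most $k+\log^{A_2}M$. Since $k\log M\le\varepsilon^{-1}\Phi_M(k)$, the theorem follows with $A=A_2+1$.
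\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the $F_\Sigma$-set given by $\rho$, so that $b=b(X)=\delta N$. Theorem \ref{thm:LLM} gives a cover $C$ of degree $M=N+k$, where $k\ge0$ and both $k$ and $D(X,C)$ are at most $c_0b\log(e/\delta)$. In particular $M=O(N)$. If $k=0$ we are done. Otherwise Theorem \ref{thm:shrink} gives a cover $C'$ of degree $N$ with $D(C,C')=O(\Phi_M(k)+\log^AM)$. Now
$$\Phi_M(k)\le\max\{k,b\}\log(eM/b)=O\left(b\log^2(e/\delta)\right).$$
The first estimate follows from the triangle inequality on dividing by $N$. The second follows because $\delta\ge1/N$ and $x\log^A(e^A/x)$ is increasing on $(0,1]$.
\end{proof}

\appendix
\section{A lower bound for the stability rate}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix a hyperbolic metric on $S$ and put $L=\frac1{20}\log(1/\delta)$. Since $G$ is residually finite, there are covers $C$ of arbitrarily large degree $M$ with injectivity radius greater than $10L$. A ball of radius $10L$ contains $O(\delta^{-1/2})$ points over $*$. So for small $\delta$ we can choose $n=\lfloor\delta M/2\rfloor$ such points at pairwise distances greater than $10L$. From each of them draw a geodesic slit, of length between $L$ and $2L$, to another point over $*$.

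Cut two copies of $C$ along the slits and glue them crosswise. This is a double cover of $C$ branched at the $2n$ ends of the slits. The preimage of $\mathcal R$ is the Schreier graph of an $F_\Sigma$-set $X$ with $N=2M$ points and $b(X)=4n\le\delta N$.

A circle of radius less than $L$ about a chosen point crosses its slit once, so its lifts to the double cover are not closed. For some constant $c_1$, any such circle is homotopic within its $c_1$-neighbourhood to a closed path in the Schreier graph of $C$. The word read along this path is trivial in $G$. If the radius lies between $2c_1$ and $L-2c_1$, then the homotopy avoids the branch points, and the lifts of the path are not closed either.

Using the radii that are multiples of $3c_1$, we obtain at least a constant times $nL$ edge-disjoint paths in the Schreier graph of $X$. None of them is closed, and each reads a word that is trivial in $G$. No such path exists in the Schreier graph of a cover. Hence $D(X,C')$ is at least a constant times $\delta N\log(1/\delta)$ for every cover $C'$, of any degree.
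\end{proof}

\begin{thebibliography}{KLLT}

\bibitem[AP]{AP} G. Arzhantseva and L. P\u{a}unescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. 269 (2015), 745--757.

\bibitem[BL]{BL} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. 278 (2020), 108298.

\bibitem[BLT]{BLT} O. Becker, A. Lubotzky and A. Thom, \emph{Stability and invariant random subgroups}, Duke Math. J. 168 (2019), 2207--2234.

\bibitem[BM]{BM} O. Becker and J. Mosheiff, \emph{Abelian groups are polynomially stable}, Int. Math. Res. Not. (2021).

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[GR]{GR} L. Glebsky and L. M. Rivera, \emph{Almost solutions of equations in permutations}, Taiwanese J. Math. 13 (2009), 493--500.

\bibitem[Io]{Io} A. Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. 279 (2020), 108729.

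\bibitem[Ja]{Ja} O. Janzer, \emph{Rainbow Tur\'an number of even cycles, repeated patterns and blow-ups of cycles}, arXiv:2006.01062.

\bibitem[JS]{JS} O. Janzer and B. Sudakov, \emph{On the Tur\'an number of the hypercube}, arXiv:2211.02015.

\bibitem[KM]{KM} J. Kahn and V. Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. 182 (2015), 1--72.

\bibitem[KLLT]{KLLT} J. Kim, J. Lee, H. Liu and T. Tran, \emph{Rainbow cycles in properly edge-colored graphs}, Combinatorica 44 (2024).

\bibitem[LL]{LL} N. Lazarovich and A. Levit, \emph{Virtually free groups are stable in permutations}, arXiv:2103.05583.

\bibitem[LLM]{LLM} N. Lazarovich, A. Levit and Y. Minsky, \emph{Surface groups are flexibly stable}, J. Eur. Math. Soc. 27 (2025), 1739--1768; arXiv:1901.07182.

\bibitem[LS]{LS} A. Lubotzky and G. Salomon, \emph{$\mathbb Z^2$ is flexibly stable in the operator norm}, arXiv:2607.17578.

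\bibitem[Ore]{Ore} O. Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc. 2 (1951), 307--314.

\bibitem[Th]{Th} A. Thom, \emph{Permutation stability of the integral special linear group and applications}, arXiv:2612.24298.

\end{thebibliography}

\end{document}
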